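\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\W}{{\mathbf W}}
\newcommand{\WH}{{\mathcal{WH}}}
\newcommand{\tW}{{\tilde W}}
\newcommand{\tQ}{{\tilde Q}}
\newcommand{\tG}{{\tilde G}}
\newcommand{\tK}{{\tilde K}}
\newcommand{\tu}{{\tilde u}}
\newcommand{\tf}{{\tilde f}}
\newcommand{\uu}{{\mathbf u}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\w}{{\mathfrak w}}
\renewcommand{\S}{{\mathbf S}}

\begin{document}

\title{Two dimensional water waves with weakly localized data: global solutions and asymptotic completeness}
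\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two dimensional gravity waves in deep water, in holomorphic coordinates. We prove global existence and modified scattering for small data with $\sigma>\frac{11}4$ derivatives and a spatial weight of order $\theta>\frac12+\frac5{8\sigma-12}$. This threshold is sharp for the dispersive decay bound. Earlier results require $\theta\ge1$. We also show that every small asymptotic profile in a matching class is attained by exactly one small solution of finite energy.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the long time motion of a two dimensional, incompressible, irrotational fluid of infinite depth, with gravity and no surface tension.

For small localized data, Wu~\cite{Wu} obtained almost global solutions. Global solutions were constructed by Ionescu-Pusateri~\cite{IP} and Alazard-Delort~\cite{AD}, and then at much lower regularity by Ifrim-Tataru~\cite{IT}, building on Hunter-Ifrim-Tataru~\cite{HIT}. Wang~\cite{Wang} allowed data of infinite energy. The strongest result known to us is due to Ai-Ifrim-Tataru~\cite{AIT2}, who need $\sigma>\frac{11}4$ derivatives and one scaling vector field at the $\dot H^{\frac14}$ level. In three dimensions the localization was weakened by Zheng~\cite{Zheng} and removed by Ifrim-Pineau-Tataru~\cite{IPT}. As explained in \cite{IPT}, its removal is not expected in two dimensions, where the problem is focusing.

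All the two dimensional results above use the scaling vector field, and hence a full power of the spatial variable as a weight. For the cubic NLS, by contrast, any power above $\frac12$ suffices, see Hayashi-Naumkin~\cite{HN}. Here we obtain:

(i) global solutions with fractional weights, at every regularity allowed in \cite{AIT2}. The order of the weight is optimal up to the endpoint, and approaches $\frac12$ for smooth data;

(ii) existence and uniqueness of a solution with prescribed asymptotic profile. For the cubic NLS this goes back to Ozawa~\cite{Ozawa}, see also \cite{IT-nls,IT-wp}. We know of no earlier result of this kind for the present problem, even for smooth profiles.

We use the formulation of \cite{HIT}. A function of $\alpha\in\mathbb R$ is called holomorphic if its Fourier transform is supported in $(-\infty,0]$. The projector onto such functions is $P$, and $\bar P=1-P$. The surface is parametrized conformally by $\alpha+W$, and $Q$ is the complex velocity potential. Both $W$ and $Q$ are holomorphic. With
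\[
\W=W_\alpha,\qquad R=\frac{Q_\alpha}{1+\W},\qquad Y=\frac{\W}{1+\W},\qquad F=R+P[\bar RY-R\bar Y],
\]
the equations are
\begin{equation}\label{ww}
\left\{\begin{aligned}
&W_t+F(1+W_\alpha)=0,\\
&Q_t+FQ_\alpha-iW+P[|R|^2]=0.
\end{aligned}\right.
\end{equation}
They imply
\begin{equation}\label{R-eq}
R_t+bR_\alpha=i\,\frac{\W-a}{1+\W},\qquad b=2\Re(R-P[R\bar Y]),\qquad a=2\Re\big(i\bar P[\bar RR_\alpha]\big).
\end{equation}
Setting $\Lambda=|D|^{\frac12}$, we encode the state in a single complex function,
\[
u=\Re W+i\Lambda^{-1}\Re R,\qquad W=P(u+\bar u),\qquad R=-i\Lambda P(u-\bar u).
\]
The linear flow is then $u_t=i\Lambda u$. The system \eqref{ww} is invariant under $u\to\bar u(-t,\alpha)$, under $u\to-u(t,-\alpha)$, and under the scaling $u\to e^hu(e^{-h/2}t,e^{-h}\alpha)$.

Next we describe the function spaces. We write $\|\cdot\|_*$ for the $\dot H^{\frac14}$ norm, $E^s=\dot H^{\frac14}\cap\dot H^s$ and $E^\infty=\bigcap_{s\ge1} E^s$. The dilations $\D_hu(\alpha)=e^{-h/4}u(e^{-h}\alpha)$ are unitary in $\dot H^{\frac14}$, and we use them to measure localization:
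\[
\|u\|_{\WH^{\theta,\sigma}}=\|u\|_{E^\sigma}+[u]_\theta,\qquad [u]_\theta=\sup_{0<h\le1}h^{-\theta}\|\D_hu-u\|_*,\qquad 0<\theta\le1.
\]
Note that $[u]_1=\|(\alpha\partial_\alpha+\frac14)u\|_*$. Cutting $u$ smoothly at $|\alpha|\approx h^{-1}$ shows that
\begin{equation}\label{weight}
\|u\|_{\WH^{\theta,\sigma}}\lesssim\|u\|_{H^\sigma}+\|\langle\alpha\rangle^\theta u\|_{H^{5/4}}.
\end{equation}
We call the pair $(\theta,\sigma)$ \emph{admissible} if
\[
\sigma>\frac{11}4,\qquad \theta(\sigma):=\frac12+\frac5{8\sigma-12}<\theta\le1.
\]
With $u_\lambda=P_\lambda u$, $\lambda\in2^{\mathbb Z}$, denoting the Littlewood-Paley pieces, our pointwise norms are
\[
\|u\|_X=\sum_\lambda(\lambda^{\frac12}+\lambda^{\frac54})\|u_\lambda\|_{L^\infty},\qquad
\|\psi\|_\Y=\sum_\lambda(\lambda+\lambda^2)\sup_{\lambda\le|\xi|\le2\lambda}|\psi(\xi)|.
\]

The Fourier transform $\FF$ is taken to be unitary, and $\check\psi=\FF^{-1}\psi$. To describe the asymptotics we set $\omega=t/(2\alpha)$, $\phi=t^2/(4\alpha)$ and
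\[
\Phi_t\psi=\psi\,e^{2i\xi^4|\psi|^2\ln t},\qquad
\A_t\psi(\alpha)=2e^{-\frac{i\pi}4}t^{-\frac12}|\omega|^{\frac32}e^{i|\phi|}\psi(-\omega|\omega|).
\]
The map $\A_t$ is an $L^2$ isometry. We let $\cZ_t\psi=\A_t\psi$ for $\alpha>0$, and $\cZ_t\psi=\overline{\A_t\psi}$ for $\alpha<0$. By time reversal, it is enough to consider $t\ge0$.

\begin{theorem}\label{t:global}
a) (Global solutions) Let $(\theta,\sigma)$ be admissible, and let $\epsilon$ be small depending on $(\theta,\sigma)$. If
\begin{equation}\label{data}
\|u(0)\|_{\WH^{\theta,\sigma}}\le\epsilon,
\end{equation}
then the solution to \eqref{ww} is global, and
\begin{equation}\label{main-bounds}
\|u(t)\|_{E^\sigma}\lesssim\epsilon\langle t\rangle^{C\epsilon^2},\qquad\|u(t)\|_X\lesssim\epsilon\langle t\rangle^{-\frac12}.
\end{equation}

b) (Asymptotic profile) There are $\delta=\delta(\theta,\sigma)>0$ and a unique $\Psi$ with $\|\Psi\|_\Y\lesssim\epsilon$ such that, for $t\ge1$,
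\begin{equation}\label{asymptotics}
\begin{aligned}
u(t)&=e^{it\Lambda}\FF^{-1}\Phi_t\Psi+O_{\dot H^1}(\epsilon t^{-\delta}),\\
(\W,R)(t)&=-i(\omega^2,\omega)\,\cZ_t\Phi_t\Psi+O_{L^\infty}(\epsilon t^{-\frac12-\delta}).
\end{aligned}
\end{equation}

c) (Optimality) If $\sigma>\frac{11}4$ and $0<\theta<\theta(\sigma)$, then there is no constant for which the $X$ bound in \eqref{main-bounds} holds for all small $\epsilon$ and all data satisfying \eqref{data}.
\end{theorem}

The case $\theta=1$ of (a) recovers the global existence and decay in \cite{AIT2}; the two smallness conditions are equivalent by \eqref{equiv} below. Since $\theta(\sigma)<1$ for every $\sigma>\frac{11}4$, the class of data is always enlarged, at no cost in regularity. By \eqref{weight}, any weight $\langle\alpha\rangle^\theta$ with $\theta>\frac12$ suffices for smooth data. For example, the data $W(0)=\epsilon e^{-i\alpha}(\alpha-i)^{-q}$, $Q(0)=0$ is covered for $q>1$, while a full vector field requires $q>\frac32$. Part (c) concerns the decay bound only. We make no claim about global existence when $\theta\le\theta(\sigma)$.

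Our second result inverts the map $u(0)\to\Psi$ at finite energy, with an arbitrarily small loss in the exponents.

\begin{theorem}\label{t:complete}
Let $(\theta_0,\sigma_0)$ and $(\theta,\sigma)$ be admissible, with $\theta_0<\theta$ and $\sigma_0<\sigma$, and let $\epsilon$ be small.

a) (Regularity and uniqueness) If $\|u(0)\|_{\WH^{\theta,\sigma}\cap L^2}\le\epsilon$, then $\|\check\Psi\|_{\WH^{\theta_0,\sigma_0}\cap L^2}\lesssim\epsilon$. Two such solutions with the same profile $\Psi$ coincide.

b) (Existence) Every $\Psi$ with $\|\check\Psi\|_{\WH^{\theta,\sigma}\cap L^2}\le\epsilon$ is the profile of a global solution with $\|u(0)\|_{\WH^{\theta_0,\sigma_0}\cap L^2}\lesssim\epsilon$.
\end{theorem}

The proofs rest on the energy estimates of \cite{AIT1} and on two observations. First, the vector field can be replaced by a comparison of the solution with its rescalings, which only requires Lipschitz dependence on the data. Second, if $\sigma>\frac{11}4$ then Sobolev embeddings handle all frequencies above a threshold slightly lower than $t^{\frac12}$, and below that threshold the normal form of \cite{HIT} is bounded.

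Several ideas are borrowed. Running the bootstrap for a family of solutions, in order to exploit the linearized equation, comes from \cite{AIT2}. Deducing fractional regularity from Lipschitz bounds is in the spirit of Tartar~\cite{Tartar}. We control the Fourier transform of the profile as in \cite{HN,IP}, and derive its asymptotic equation by a variant of the wave packet testing of \cite{IT-nls,IT}. A time dependent regularization of the final state also appears in \cite{IT-nls}.

Section~\ref{s:boot} contains the bootstrap, the normal form and the weighted bound. Theorem~\ref{t:global} is proved in Section~\ref{s:decay}, and Theorem~\ref{t:complete} in Section~\ref{s:final}.

\section{The bootstrap setup}\label{s:boot}

We use small exponents $\nu\ll\eta\ll\beta\ll1$, chosen from right to left depending on $(\theta,\sigma)$. The positive constants $c$ and $C$ appearing in exponents do not depend on them, and may change from line to line. We then fix a large constant $C_0$, and finally take $\epsilon\ll C_0^{-2}$. The letter $\kappa$ stands for any exponent of size $O(C_0^2\epsilon^2)$, so $\kappa\ll\nu$.

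Let $\B$ be the ball defined by \eqref{data}. It is convex, and invariant under $\D_h$ for $h\ge0$. We introduce the stronger pointwise norm
\[
\|u\|_Z=\sum_\lambda\langle\lambda\rangle^{\frac54}\|u_\lambda\|_{L^\infty},\qquad\|u\|_X\lesssim\|u\|_Z\lesssim\|u\|_{E^2}.
\]
Our bootstrap assumption is that \emph{every} solution with data in $\B$ exists on $[0,T_*]$ and satisfies
\begin{equation}\label{boot}
\|u(t)\|_X\le C_0\epsilon\langle t\rangle^{-\frac12},\qquad\|u(t)\|_Z\le C_0\epsilon\langle t\rangle^{-\frac12+\nu}.
\end{equation}
We will prove the same bounds with a constant independent of $C_0$.

The results we need from \cite{AIT1}, see also \cite[Sections 2 and 3]{AIT2}, involve the control norms
\begin{gather*}
A=\|(\W,Y)\|_{L^\infty}+\|\Lambda R\|_{L^\infty\cap B^0_{\infty,2}},\qquad
A_{\frac14}=\|\W\|_{\dot B^{1/4}_{\infty,2}}+\|R\|_{\dot B^{3/4}_{\infty,2}},\\
A^\sharp=\||D|^{\frac14}\W\|_{L^4}+\||D|^{\frac34}R\|_{L^4}.
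\end{gather*}
We state them in integrated form. By time reversal they hold in both time directions.

\begin{proposition}[\cite{AIT1,AIT2}]\label{p:AIT}
The system \eqref{ww} is locally well-posed for $u\in E^\sigma$ with $A\ll1$. The solution persists, together with any higher regularity, while $A\ll1$ and $A_{\frac14}\in L^2_t$. If $A,A^\sharp\ll1$ between the times $t'$ and $t$, then for $s\ge0$
\[
\|(\W,R)(t)\|_{\dot H^s\times\dot H^{s+1/2}}\lesssim\exp\Big(C_s\Big|\int_{t'}^tA_{\frac14}^2\Big|\Big)\|(\W,R)(t')\|_{\dot H^s\times\dot H^{s+1/2}}.
\]
If $(w,q)$ solves the linearization of \eqref{ww} and $r=q-Rw$, then $(w,r)$ obeys the same bound with $s=\frac14$.
\end{proposition}

As in \cite[Section 3]{AIT2}, we also use the standard fact that smooth solutions are differentiable with respect to parameters. Precisely, a $C^1$ curve of data in $E^\infty$ produces a $C^1$ curve of solutions in $E^\infty$, whose derivative solves the linearized equation.

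\begin{proposition}\label{p:energy}
Assume \eqref{boot}. Let $u,u'$ be solutions with data in $\B$, and let $\dot u$ be a linearized solution around $u$. Then for $t,t'\in[0,T_*]$ and fixed $s\ge1$ we have
\begin{gather}
\|u(t)\|_{\dot H^s}\lesssim\langle t+t'\rangle^\kappa\|u(t')\|_{\dot H^s},\qquad
\|\dot u(t)\|_*\lesssim\langle t+t'\rangle^\kappa\|\dot u(t')\|_*,\label{two-way}\\
\|u(t)-u'(t)\|_*\lesssim\langle t\rangle^\kappa\|u(0)-u'(0)\|_*,\qquad
\|u(t)\|_{E^\sigma}\lesssim\epsilon\langle t\rangle^\kappa.\label{lip}
\end{gather}
\end{proposition}

\begin{proof}
We have $A+A_{\frac14}\lesssim\|u\|_X$ and $A^\sharp\lesssim\|u\|_X^{1/2}\|u\|_{\dot H^{3/2}}^{1/2}$. The first bound in \eqref{two-way} holds as long as $A^\sharp\ll1$. With $s=\frac32$ it gives $A^\sharp\lesssim C_0\epsilon$, so by continuity it holds throughout.

If $\dot u$ corresponds to the variation $(w,\dot R)$ of $(W,R)$, then
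\[
r_\alpha=(1+\W)\dot R-R_\alpha w,\qquad\dot R=(1-Y)(r_\alpha+R_\alpha w).
\]
Functions in $L^\infty\cap\dot H^{\frac12}$ are multipliers of $\dot H^{\pm\frac14}$. Also, $\|R_\alpha w\|_{\dot H^{-1/4}}\lesssim\|R_\alpha w\|_{L^{4/3}}\lesssim\|R_\alpha\|_{L^2}\|w\|_*$. Hence
\begin{equation}\label{equiv}
\|(w,r)\|_{\dot H^{1/4}\times\dot H^{3/4}}\approx\|\dot u\|_*\quad\text{up to a factor }(1+\|u\|_{\dot H^{3/2}})^2,
\end{equation}
and the second bound in \eqref{two-way} follows.

For smooth data, we integrate this bound along the segment from $u(0)$ to $u'(0)$, which lies in $\B$. This gives the Lipschitz estimate. In general we first apply $P_{\le\lambda}$ to the segment. By continuous dependence, for large $\lambda$ the resulting solutions satisfy \eqref{boot} with $2C_0$, and we may pass to the limit. Taking $u'=0$ gives the $\dot H^{\frac14}$ part of the last bound.
\end{proof}

The solutions with data in $\B$ are thus uniformly bounded in $E^\sigma$ on $[0,T_*]$. They extend past $T_*$ by a uniform time, and they are equicontinuous in $E^2\subset Z$, because $u_t$ is bounded in $\dot H^{\frac14}$ by Lemma~\ref{l:N} below. Improving \eqref{boot} therefore proves Theorem~\ref{t:global}(a). For $t\le1$ the improvement follows from \eqref{lip}, so from here on $t\ge1$.

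\subsection{The normal form transformation}
By \eqref{ww} and \eqref{R-eq} we have $W_t+R+g=0$ and $R_t-i\W+k=0$, where
\[
m=P[\bar RY-R\bar Y],\qquad g=R\W+m(1+\W),\qquad k=bR_\alpha+i\W Y+ia(1-Y).
\]
Equivalently,
\[
u_t=\V(u):=i\Lambda u+\cQ(u),\qquad\cQ(u)=-\Re g-i\Lambda^{-1}\Re k.
\]
With $\rho=2\Re W$, the normal form variables of \cite{HIT} are
\[
\tW=W-P[\rho\W],\qquad\tQ=Q-P[\rho R].
\]
Using $\rho_t=-2\Re(R+g)$, $FQ_\alpha=(R+g)R$ and $\W-Y=\W Y$, we compute
\begin{equation}\label{GK}
\left\{\begin{aligned}
\tW_t+\tQ_\alpha&=\tG:=P\big[\W(\bar RY+2\Re g-m)-\bar\W(R\bar Y)+\rho g_\alpha\big],\\
\tQ_t-i\tW&=\tK:=P\big[R\bar g+\rho k\big].
\end{aligned}\right.
\end{equation}
Each term is the projection of an \emph{outer factor} $\W$, $\bar\W$, $R$ or $\rho$ times an \emph{inner factor}, which is at least quadratic. The cubic parts $\tG^{(3)},\tK^{(3)}$ are obtained by replacing $Y,m,g,k$ with $\W,m_2,g_2,k_2$, where
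\[
m_2=P[\bar R\W-R\bar\W],\qquad g_2=R\W+m_2,\qquad k_2=RR_\alpha+i\W^2+P[|R|^2]_\alpha.
\]

Since $\tQ_\alpha=R-WR_\alpha-P[\bar WR]_\alpha$, the function $\tu=\Re\tW+i\Lambda^{-1}\Re\tQ_\alpha$ is exactly quadratic in $u$. Precisely, $\tu=u+B(u,u)$, where $B$ is the symmetric real bilinear form given by
\begin{equation}\label{B}
B(u,u)=-\Re P[\rho\W]-i\Lambda^{-1}\Re\big(WR_\alpha+P[\bar WR]_\alpha\big).
\end{equation}
In these terms \eqref{GK} reads
\begin{equation}\label{N}
\tu_t-i\Lambda\tu=N(u):=\Re\tG+i\Lambda^{-1}\Re\tK_\alpha.
\end{equation}

\begin{lemma}\label{l:N}
Let $x=\|u\|_X\ll1$ and $\mathfrak e=\|u\|_{E^\sigma}$. Then $\|\cQ(u)\|_*\lesssim\mathfrak e^2(1+\mathfrak e)$, and
\begin{align}
\|g\|_{H^{7/4}}+\|k\|_{H^{5/4}}&\lesssim x\mathfrak e(1+\mathfrak e),\label{gk}\\
\|N(u)\|_*&\lesssim\|u\|_Z\,x\mathfrak e(1+\mathfrak e),\label{N-est}\\
\|(\tG-\tG^{(3)},\tK-\tK^{(3)})\|_{L^2}&\lesssim\|u\|_Z\,(x\mathfrak e)^{\frac32}.\label{quartic}
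\end{align}
\end{lemma}

\begin{proof}
By the Moser inequality we have $\|(\W,Y)\|_{H^{7/4}}+\|R\|_{H^{9/4}}\lesssim\mathfrak e$, while $\|(\W,Y,R)\|_{L^\infty}\lesssim x$. The tame product estimates show that $R\bar Y$, $R\W$, $\W Y$ and $m$ are $O(x\mathfrak e)$ in $H^{\frac74}$, and that $RR_\alpha$, $\bar RR_\alpha$ and $a$ are $O(x\mathfrak e)$ in $H^{\frac54}$. The remaining terms in $g$ and $k$ are $m\W$, $R_\alpha\Re P[R\bar Y]$ and $aY$, for which we use the algebra property. This proves \eqref{gk}. H\"older's inequality gives $\|k\|_{\dot H^{-1/4}}\lesssim\|k\|_{L^{4/3}}\lesssim\mathfrak e^2$, and the bound for $\cQ$ follows.

For \eqref{N-est} we must estimate $\tG$ in $H^{\frac14}$ and $\tK$ in $H^{\frac34}$. The inner factors were just estimated. The outer factors are multipliers of norm $O(\|u\|_Z)$ in the respective spaces, since $B^s_{\infty,1}\cdot H^s\subset H^s$ for $s>0$.

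For \eqref{quartic} we place the outer factor in $L^\infty$. The cubic and higher part of each inner factor is $O(x^2\mathfrak e)$ in $L^2$, except for $m\W_\alpha$ and $R_\alpha\Re P[R\bar Y]$. For these we use
\[
\|(m,P[R\bar Y])\|_{L^4}\lesssim x\|Y\|_{L^4}\lesssim x^{\frac32}\mathfrak e^{\frac12},\qquad\|(\W_\alpha,R_\alpha)\|_{L^4}\lesssim\mathfrak e.
\]
Since $x\lesssim\mathfrak e$, this suffices.
\end{proof}

The form $B$ loses a derivative, so we truncate it. Because $\sigma>\frac{11}4$, we can fix $\ell\in(\frac13,\frac12)$ with $\ell(\sigma-\frac74)>\frac12$. We set
\[
\Theta=t^\ell,\qquad\Pi=P_{\le\Theta},
\]
where the symbol of $P_{\le\Theta}$ is a fixed even cutoff function of $\xi/\Theta$.

\begin{proposition}\label{p:nf}
Let $t\ge1$, and let $U$ satisfy
\begin{equation}\label{size}
\|U\|_X\lesssim C_0\epsilon t^{-\frac12},\qquad\|U\|_Z\lesssim C_0\epsilon t^{-\frac12+\nu},\qquad\|U\|_{E^\sigma}\lesssim\epsilon t^\kappa.
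\end{equation}
Then the following bounds hold, also when $\Theta$ is replaced by a comparable number:
\begin{align}
\|\Pi B(U,w)\|_*&\lesssim C_0\epsilon\|w\|_*,\label{B-lip}\\
\|\Pi B(U,U)\|_{E^\sigma}+t^{\frac12}\|\Pi B(U,U)\|_Z&\lesssim C_0^2\epsilon^2t^{-c},\label{B-small}\\
\|(1-\Pi)U\|_{E^2}+t^{\frac12}\|(1-\Pi)U\|_Z&\lesssim\epsilon t^{-c},\label{high}\\
\|N(U)\|_*+\|(1-\Pi)\cQ(U)\|_*&\lesssim\epsilon t^{-1+\nu+\kappa}.\label{source}
\end{align}
\end{proposition}

\begin{proof}
For $1\le p,q,r\le\infty$ with $\frac1r=\frac1p+\frac1q$, the formula \eqref{B} gives
\[
\|P_\lambda B(U_\mu,w_{\mu'})\|_{L^r}\lesssim(\mu+\mu')\|U_\mu\|_{L^p}\|w_{\mu'}\|_{L^q}.
\]
Here $\Lambda^{-1}$ causes no loss, because the holomorphic product $WR_\alpha$ contributes only when $\lambda\gtrsim\mu+\mu'$. If $1<q<\infty$, then $w_{\mu'}$ may be replaced by $P_{\le\mu'}w$. Separating low-high, high-high and high-low interactions, we obtain
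\[
\|P_\lambda B(U,w)\|_{L^2}\lesssim\|U\|_Z\Big(\lambda\sum_{\mu\approx\lambda}\|w_\mu\|_{L^2}+\sum_{\mu\gtrsim\lambda}\|w_\mu\|_{L^2}\Big)+\lambda\sum_{\mu\approx\lambda}\|U_\mu\|_{L^4}\|w\|_{L^4}.
\]
By symmetry, the last term can be omitted when $w=U$. Square summing over $\lambda\lesssim\Theta$ yields
\[
\|\Pi B(U,w)\|_*\lesssim\big(\Theta\|U\|_Z+\|U\|_Z^{\frac12}\|U\|_{E^\sigma}^{\frac12}\big)\|w\|_*,\qquad
\|\Pi B(U,U)\|_{E^\sigma}\lesssim\Theta\|U\|_Z\|U\|_{E^\sigma}.
\]
As $\Theta\|U\|_Z\lesssim C_0\epsilon t^{-c}$, this gives \eqref{B-lip} and the first part of \eqref{B-small}. The same decomposition shows that
\[
\langle\lambda\rangle^{\frac54}\|P_\lambda B(U,U)\|_{L^\infty}\lesssim\langle\lambda\rangle\|U\|_Z^2.
\]
We sum this over $t^{-4}\le\lambda\lesssim\Theta$, and use Bernstein's inequality and the $\dot H^{\frac14}$ bound for $\lambda<t^{-4}$. This completes \eqref{B-small}.

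Bernstein's inequality also gives $\|(1-\Pi)U\|_Z\lesssim\Theta^{\frac74-\sigma}\|U\|_{E^\sigma}$, so \eqref{high} follows from the choice of $\ell$. Finally, \eqref{source} follows from \eqref{N-est} and \eqref{gk}, since
\[
\|(1-\Pi)\cQ(U)\|_*\lesssim\Theta^{-\frac32}(\|g\|_{H^{7/4}}+\|k\|_{H^{5/4}}),\qquad\Theta^{-\frac32}\le t^{-\frac12}.\qedhere
\]
\end{proof}

\subsection{Localization of the profile}
Our solutions satisfy \eqref{size}. We define their truncated profile by
\[
f(t)=\Pi e^{-it\Lambda}\tu(t).
\]
Then $u-e^{it\Lambda}f=(1-\Pi)u-\Pi B(u,u)$, so
\begin{equation}\label{compare}
\|u-e^{it\Lambda}f\|_{E^2}+t^{\frac12}\|u-e^{it\Lambda}f\|_Z\lesssim\epsilon t^{-c}.
\end{equation}
The next proposition takes the place of the vector field estimate.

\begin{proposition}\label{p:profile}
Assume \eqref{boot}. Then $\|f(t)\|_{E^\sigma}\lesssim\epsilon t^\kappa$ and $[f(t)]_\theta\lesssim\epsilon t^{\nu+\kappa}$.
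\end{proposition}

\begin{proof}
The first bound follows from \eqref{lip} and \eqref{B-small}. For $u_0\in\B$, let $\tf[u_0](t)=e^{-it\Lambda}\tu(t)$ be the untruncated profile of the solution with data $u_0$. By \eqref{lip}, \eqref{B-lip} and \eqref{N-est},
\begin{equation}\label{f-lip}
\|P_{\le\Theta'}(\tf[u_0]-\tf[u_0'])(t)\|_*\lesssim t^\kappa\|u_0-u_0'\|_*,\qquad
\|\partial_t\tf[u_0](t)\|_*\lesssim\epsilon\langle t\rangle^{-1+\nu+\kappa},
\end{equation}
where $\Theta'\approx\Theta$. The second bound is valid for all $t\in[0,T_*]$.

Let $0<h\le1$ and $u_0'=e^{-5h/4}u_0$. Both $u_0'$ and $\D_hu_0$ lie in $\B$, and the corresponding solutions are rescalings of each other. The normal form commutes with scaling, so
\[
\D_h\tf[u_0'](e^{-h/2}t)=e^{-5h/4}\tf[\D_hu_0](t).
\]
Therefore
\[
\begin{aligned}
(\D_h-1)\tf[u_0](t)={}&\D_h\big(\tf[u_0](t)-\tf[u_0'](t)\big)+\D_h\big(\tf[u_0'](t)-\tf[u_0'](e^{-h/2}t)\big)\\
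&+(e^{-5h/4}-1)\tf[\D_hu_0](t)+\big(\tf[\D_hu_0](t)-\tf[u_0](t)\big).
\end{aligned}
\]
We apply $\Pi$, using $\Pi\D_h=\D_hP_{\le e^h\Theta}$ and \eqref{f-lip}. In $\dot H^{\frac14}$, the first three terms are $O(\epsilon ht^{\nu+\kappa})$ and the last is $O(\epsilon h^\theta t^\kappa)$. It remains to account for the commutator $[\D_h,\Pi]=\D_h(P_{\le\Theta}-P_{\le e^h\Theta})$. The multiplier here has size $O(h)$ and is supported in $|\xi|\lesssim\Theta$, so its contribution is $O(\epsilon ht^\kappa)$.
\end{proof}

Admissibility is exactly the condition that allows us to choose $\tau$ with
\[
\frac1{2\theta}<\tau<1,\qquad(1-\tau)\Big(\sigma-\frac14\Big)>\frac54.
\]

\begin{lemma}\label{l:L1}
Let $\w(\xi)=|\xi|^{\frac34}\langle\xi\rangle^{\frac54}$. For every $f\in\WH^{\theta,\sigma}$,
\[
\w(\lambda)\|\langle\lambda\alpha\rangle^cf_\lambda\|_{L^1}\lesssim\langle\lambda\rangle^{-c}\|f\|_{E^\sigma}^{1-\tau}\|f\|_{\WH^{\theta,\sigma}}^\tau.
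\]
\end{lemma}

\begin{proof}
Fix $0\le\chi\in C_c^\infty(0,1)$ with integral one. For $L\ge1$, set $M_L=\int L\chi(Lh)\D_h\,dh$. The generator of $\D_h$ is $-\alpha\partial_\alpha-\frac14$, and both $\chi'$ and $(h\chi)'$ have mean zero. Hence
\begin{equation}\label{ML}
\|f-M_Lf\|_*+\|L\partial_LM_Lf\|_*+L^{-1}\|\alpha\partial_\alpha M_Lf\|_*\lesssim L^{-\theta}\|f\|_{\WH^{\theta,\sigma}}.
\end{equation}
Plancherel's theorem gives $\lambda^{\frac14}\|\lambda\alpha P_\lambda w\|_{L^2}\lesssim\|\alpha w_\alpha\|_*+\|w\|_*$. Writing $f=(f-M_Lf)+M_Lf$, we deduce that
\begin{equation}\label{tail}
\lambda^{\frac14}\|f_\lambda\|_{L^2(\langle\lambda\alpha\rangle\ge L)}\lesssim\min\big\{L^{-\theta}\|f\|_{\WH^{\theta,\sigma}},\ \langle\lambda\rangle^{\frac14-\sigma}\|f\|_{E^\sigma}\big\}.
\end{equation}
By Cauchy-Schwarz,
\[
\lambda^{\frac34}\|f_\lambda\|_{L^1(L\le\langle\lambda\alpha\rangle\le2L)}\lesssim L^{\frac12-\tau\theta}\langle\lambda\rangle^{-(1-\tau)(\sigma-\frac14)}\|f\|_{E^\sigma}^{1-\tau}\|f\|_{\WH^{\theta,\sigma}}^\tau.
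\]
We conclude by summing over dyadic $L$.
\end{proof}

For the profile, this gives
\begin{equation}\label{f-L1}
\w(\lambda)\|\langle\lambda\alpha\rangle^cf_\lambda(t)\|_{L^1}\lesssim\epsilon t^{\tau\nu+\kappa}\langle\lambda\rangle^{-c}.
\end{equation}
For $\lambda\ge t^{-2}$ we combine this with the usual dispersive estimate
\begin{equation}\label{disp}
\|e^{it\Lambda}f_\lambda\|_{L^\infty}\lesssim t^{-\frac12}\lambda^{\frac34}\|f_\lambda\|_{L^1},
\end{equation}
and for $\lambda<t^{-2}$ we use Bernstein's inequality. Together with \eqref{compare}, we obtain
\begin{equation}\label{Z-closed}
\|e^{it\Lambda}f\|_Z+\|u\|_Z\lesssim\epsilon t^{-\frac12+\tau\nu+\kappa}\ln(2t)\lesssim\epsilon t^{-\frac12+\nu},
\end{equation}
since $\tau<1$. This improves the second bound in \eqref{boot}.

\section{Pointwise decay}\label{s:decay}

\subsection{Testing by packets}
Let $T$ be large, $T\le t\le\min\{2T,T_*\}$ and $T^{-\eta}\le|\xi_0|\le T^\eta$. We test the normal form variable against an exact linear wave with frequency close to $\xi_0$:
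\[
\hat\varphi(\xi)=\frac{T^\eta}{|\xi_0|}\chi\Big(T^\eta\Big(\frac\xi{\xi_0}-1\Big)\Big),\qquad\uu=e^{it\Lambda}\varphi,\qquad
\gamma(t)=\langle\tu,\uu\rangle_{L^2}=\int\hat f(t)\hat\varphi\,d\xi.
\]
The bound \eqref{f-L1} controls both the size and the H\"older norm of $\hat f$. It gives
\begin{equation}\label{gamma-f}
\w(\xi_0)|\gamma(t)|\lesssim\epsilon T^\nu,\qquad
\w(\xi_0)|\hat f(t,\xi)-\gamma(t)|\lesssim\epsilon T^{-c\eta}\quad\text{if }|\xi/\xi_0-1|\le T^{-\eta}.
\end{equation}

\begin{proposition}\label{p:ode}
Assume \eqref{boot}. Then
\begin{equation}\label{ode}
\partial_t\gamma=\frac{2i}t\xi_0^4|\gamma|^2\gamma+O\big(\epsilon\,\w(\xi_0)^{-1}T^{-1-c\eta}\big).
\end{equation}
\end{proposition}

We first draw the consequences. By \eqref{ode}, $\w(\xi_0)|\gamma|$ varies by $O(\epsilon T^{-c\eta})$ on our time interval. As $\xi_0^2\le\w(\xi_0)$ and $\nu\ll\eta$, we may freeze $|\gamma|^2$ at time $T$ in \eqref{ode} and integrate. By \eqref{gamma-f}, this yields
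\[
\w\,|\hat f(t)-\Phi_{t/T}\hat f(T)|\lesssim\epsilon T^{-c\eta},\qquad T^{-\eta}\le|\xi|\le T^\eta.
\]
By \eqref{f-L1}, the remaining frequencies contribute $O(\epsilon T^{\nu-c\eta})$ to the $\Y$ norm of either term. Hence
\begin{equation}\label{increment}
\|\hat f(t)-\Phi_{t/T}\hat f(T)\|_\Y\lesssim\epsilon T^{-c\eta},\qquad1\le T\le t\le2T,
\end{equation}
where the case of bounded $T$ follows directly from \eqref{f-L1}. Since $\Phi_{t/T}$ preserves the modulus, summation over dyadic times gives
\begin{equation}\label{Y-bound}
\|\hat f(t)\|_\Y\lesssim\epsilon.
\end{equation}
The next two subsections convert this into the $X$ bound and prove Proposition~\ref{p:ode}.

\subsection{Approximation errors}
We call a function $\psi$ \emph{tame} at time $t$ if it is supported in $t^{-C\beta}\lesssim|\xi|\lesssim t^{C\beta}$ and $|\psi^{(j)}|\lesssim_jt^{C_j\beta}$ for all $j\ge0$. We write $h=O_n$ if
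\[
\|\partial_\alpha^jh\|_{L^p}\lesssim_{j,p}t^{\frac1p-\frac n2+C_j\beta},\qquad j\ge0,\quad1<p<\infty.
\]
Then $O_n\cdot O_{n'}=O_{n+n'}$ and $PO_n=O_n$. Only finitely many $j$ and $n$ are used, so the losses $C_j\beta$ are as small as we wish. When these symbols denote errors for waves of size $\epsilon$, they carry a factor $\epsilon$ which we do not display.

\begin{lemma}\label{l:wkb}
a) If $\psi$ is tame, then $e^{it\Lambda}\check\psi=\A_t\psi+O_3$. With $z=\cZ_t\psi$, the functions associated to $u=e^{it\Lambda}\check\psi$ satisfy
\[
(W,R,\W)=(1,-i\omega,-i\omega^2)z+O_3.
\]
These bounds also hold for $p=\infty$.

b) Let $h=t^{-\frac n2}\mathfrak a(\omega)e^{ij\phi}$, with $\mathfrak a$ tame and $j\in\mathbb Z$. Then $h=O_n$ and $h_\alpha=-ij\omega^2h+O_{n+2}$. If $j>0$, then $\bar Ph$ and $P_{\le t^{-1/2}}h$ are $O_{n+4}$.
\end{lemma}

\begin{proof}
a) We decompose $\psi$ dyadically and rescale each piece to unit frequency, at a total cost of $t^{C\beta}$. The phase $\alpha\xi+t|\xi|^{\frac12}$ has the single critical point $\xi=-\omega|\omega|$, with critical value $|\phi|$ and second derivative $-\frac t4|\xi|^{-\frac32}$. For $|\alpha|\approx t$, stationary phase gives $\A_t\psi$ with error $O(t^{-\frac32})$. Elsewhere, integration by parts gives $O((t+|\alpha|)^{-2})$. For the derivatives and for $(W,R,\W)$, we apply this to $|\xi|^s1_{\pm\xi>0}\psi$.

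b) We have $\phi_\alpha=-\omega^2$ and $\omega_\alpha=-2\omega^2/t$, which gives the first two claims. If $j>0$, the phase $j\phi-\alpha\xi$ is nonstationary on the support of $h$ for $\xi\ge-4t^{-\frac12}$ and large $t$. In that range $\hat h$ and its derivatives therefore decay rapidly in both $t$ and $\xi$.
\end{proof}

We now extract a tame part of the profile. With $\tilde P_\lambda$ a wider dyadic projector such that $\tilde P_\lambda P_\lambda=P_\lambda$, let
\[
f^\flat=\sum_{t^{-\beta}\le\lambda\le t^\beta}\tilde P_\lambda\big(1_{\lambda|\alpha|\le t^\beta}f_\lambda\big),\qquad
f^{lo}=\sum_{\lambda<t^{-\beta}}f_\lambda,\qquad f^{rem}=f-f^\flat-f^{lo}.
\]
We set $u^\flat=e^{it\Lambda}f^\flat$ and $u^{lo}=e^{it\Lambda}f^{lo}$.

\begin{lemma}\label{l:approx}
The function $\epsilon^{-1}\hat f^\flat$ is tame, and $\|u^\flat\|_Z+\|u^{lo}\|_Z\lesssim\epsilon t^{-\frac12+\nu}$. Moreover,
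\begin{align*}
\|u-u^\flat-u^{lo}\|_Z+\|u-u^\flat\|_X&\lesssim\epsilon t^{-\frac12-c\beta},\\
\|u-u^\flat\|_{\dot H^{1/2}\cap\dot H^2}+\|\hat f-\hat f^\flat\|_\Y+\|\w\hat f^{rem}\|_{L^\infty}&\lesssim\epsilon t^{-c\beta}.
\end{align*}
\end{lemma}

\begin{proof}
Tameness follows from \eqref{f-L1} and the spatial cutoffs. The bound \eqref{f-L1} also gives
\[
\sum_\lambda\w(\lambda)\|f^{rem}_\lambda\|_{L^1}\lesssim\epsilon t^{-c\beta}.
\]
This controls $\hat f^{rem}$, and by \eqref{disp} it controls $e^{it\Lambda}f^{rem}$ in $Z$. By \eqref{tail} we have $\|f^{rem}\|_*\lesssim\epsilon t^{-c\beta}$, which we interpolate with $\|f^{rem}\|_{\dot H^\sigma}\lesssim\epsilon t^\kappa$.

For the low frequency part we start from \eqref{Z-closed}, \eqref{f-L1} and the $\dot H^{\frac14}$ bound. Relative to these, the norms $X$, $\Y$ and $\dot H^{\frac12}\cap\dot H^2$ each gain at least $t^{-\beta/4}$. We conclude using \eqref{compare}.
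\end{proof}

We apply Lemma~\ref{l:wkb}(a) to the dyadic pieces of $f^\flat$. Using Lemma~\ref{l:approx} and \eqref{Y-bound}, we obtain
\[
\|u(t)\|_X\lesssim t^{-\frac12}\|\hat f^\flat\|_\Y+\epsilon t^{-\frac12-c\beta}\lesssim\epsilon t^{-\frac12}.
\]
This closes the bootstrap, once Proposition~\ref{p:ode} is proved.

\subsection{The evolution of $\gamma$}
We now prove Proposition~\ref{p:ode}. By reflection symmetry we may take $\xi_0<0$. Then $\uu$ is holomorphic, and \eqref{N} gives
\[
\partial_t\gamma=\tfrac12\langle\tG,\uu\rangle+\tfrac12\langle\tK,\Lambda\uu\rangle.
\]
The outer projections in \eqref{GK} can be dropped in this pairing. Since $\w(\xi_0)\|\uu\|_{H^{1/2}}\lesssim t^{C\eta}$ and $\eta\ll\beta$, errors in $(\tG,\tK)$ of size $O_{L^2}(\epsilon t^{-1-c\beta})$ are acceptable.

\medskip
{\bf A. Quartic and higher terms.} By \eqref{quartic} these are $O_{L^2}(\epsilon t^{-\frac54+2\nu})$.

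\medskip
{\bf B. Reduction to tame waves.} Each inner factor in $(\tG^{(3)},\tK^{(3)})$ is a quadratic form $\mathfrak q(u,u)$ in which at most one of the functions $\W,R$ is differentiated. Hence
\[
\|\mathfrak q(u,w)\|_{L^2}\lesssim\|u\|_X\|w\|_{\dot H^{1/2}\cap\dot H^2}+\|w\|_X\|u\|_{\dot H^{1/2}\cap\dot H^2}.
\]
In $L^\infty$, the outer factors $\W,R$ are controlled by the $X$ norm, and $\rho$ by the $Z$ norm. By Lemma~\ref{l:approx}, we may thus replace $u$ by $u^\flat+u^{lo}$ in $\rho$, and by $u^\flat$ everywhere else. The error is $O_{L^2}(\epsilon t^{-1-c\beta+C\nu})$.

\medskip
{\bf C. Expansion of the cubic terms.} Let $z=\cZ_t\hat f^\flat$ and $\rho^{lo}=2\Re u^{lo}$. For the wave $u^\flat$, Lemma~\ref{l:wkb} gives, modulo $O_4$,
\[
m_2=0,\qquad k_2=0,\qquad g_2=-\omega^3z^2,\qquad\partial_\alpha g_2=2i\omega^5z^2.
\]
The first two relations are the null structure found in \cite{IT}. Substituting, we have modulo $O_{L^2}(\epsilon t^{-2+C\beta})$
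\[
\tG^{(3)}=P\big[i\omega^5(|z|^2z+3z^3+2\rho^{lo}z^2)\big],\qquad\tK^{(3)}=P\big[i\omega^4z\bar z^2\big].
\]
With an error of the same size in $\partial_t\gamma$, we replace $\uu$ by $\A_t\hat\varphi$ and $\Lambda\uu$ by $\omega\A_t\hat\varphi$. These are supported in $\alpha>0$, where $z=\A_t\hat f^\flat$.

\medskip
{\bf D. Nonresonant terms.} The terms $z^3$ and $z\bar z^2$ lead to integrals $\epsilon t^{-\frac32}\int\mathfrak a(\omega)e^{\pm2i\phi}d\alpha$ with $\mathfrak a$ tame. One integration by parts shows that they are $O(\epsilon t^{-\frac32+C\beta})$.

The term $\rho^{lo}z^2$ leads to $\epsilon t^{-\frac32}\int\rho^{lo}\mathfrak a(\omega)e^{i\phi}d\alpha$, and we again integrate by parts. The only new contribution arises when the derivative falls on $\rho^{lo}$. On the support of $\hat\varphi$ we have $\w|\hat f^\flat|\lesssim\epsilon t^\nu$, so this contribution is at most
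\[
\|\rho^{lo}_\alpha\|_{L^\infty}\|\omega^3z^2\A_t\hat\varphi\|_{L^1}\lesssim\epsilon t^{-\frac12-\beta+\nu}\cdot t^{-\frac12+C\eta},
\]
which is acceptable.

\medskip
{\bf E. The resonant term.} For $\xi=-\omega^2$ we have $\omega^5|z|^2=4t^{-1}\xi^4|\hat f^\flat(\xi)|^2$. Since $\A_t$ is an isometry,
\[
\frac i2\int\omega^5|z|^2z\,\overline{\A_t\hat\varphi}\,d\alpha=\frac{2i}t\int\xi^4|\hat f^\flat|^2\hat f^\flat\,\hat\varphi\,d\xi.
\]
On the support of $\hat\varphi$ we have $\hat f^\flat=\hat f-\hat f^{rem}$. By Lemma~\ref{l:approx} and \eqref{gamma-f}, we can replace $\hat f^\flat$ by $\gamma$ and $\xi$ by $\xi_0$, with error $O(\epsilon\,\w(\xi_0)^{-1}T^{-1-c\eta+C\nu})$. This proves Proposition~\ref{p:ode}, and with it Theorem~\ref{t:global}(a).

\subsection{The asymptotic expansion of the solution}
At any point where $\xi^2(|\psi|+|\psi'|)\lesssim1$, we have
\begin{equation}\label{Phi-lip}
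|\Phi_s\psi-\Phi_s\psi'|\lesssim(1+|\ln s|)|\psi-\psi'|.
\end{equation}
Let $\Psi_t=\Phi_{1/t}\hat f(t)$. By \eqref{increment}, \eqref{Y-bound} and \eqref{Phi-lip}, $\Psi_t$ converges in $\Y$ to a limit $\Psi$ with $\|\Psi\|_\Y\lesssim\epsilon$, and
\begin{equation}\label{limit}
\|\Psi_t-\Psi\|_\Y+\|\hat f(t)-\Phi_t\Psi\|_\Y\lesssim\epsilon t^{-\delta},\qquad\delta=c\eta.
\end{equation}
Since $\|\check\psi\|_{\dot H^1}\lesssim\|\psi\|_\Y$, the first formula in \eqref{asymptotics} follows from \eqref{compare}. By \eqref{Phi-lip}, it determines $\Psi$ uniquely. The second formula follows from Lemmas~\ref{l:approx} and \ref{l:wkb}(a), together with the bound $\|(\omega^2,\omega)\cZ_t\psi\|_{L^\infty}\lesssim t^{-\frac12}\|\psi\|_\Y$. This proves Theorem~\ref{t:global}(b).

\subsection{Optimality of the weight}
Suppose that the $X$ bound in \eqref{main-bounds} holds for some $\theta<\theta(\sigma)$. We apply it to the data $\epsilon u_0$, divide by $\epsilon$ and let $\epsilon\to0$ at fixed $t$. By Lemma~\ref{l:N} the nonlinear term disappears in the limit, and we obtain
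\[
t^{\frac12}\|e^{it\Lambda}u_0\|_X\lesssim\|u_0\|_{\WH^{\theta,\sigma}}.
\]
For large $\lambda$, define $L$ by $L^\theta=\lambda^{\sigma-\frac14}$, and take
\[
\hat u_0(\xi)=\lambda^{-\frac34}L^{\frac12-\theta}\chi\big(L(\xi/\lambda-1)\big).
\]
Then $\|u_0\|_*\approx L^{-\theta}$ and $\|\D_hu_0-u_0\|_*\lesssim L^{-\theta}\min\{1,hL\}$, so $\|u_0\|_{\WH^{\theta,\sigma}}\lesssim1$. On the other hand, by stationary phase,
\[
\liminf_{t\to\infty}t^{\frac12}\|e^{it\Lambda}u_0\|_X\gtrsim\lambda^2\|\hat u_0\|_{L^\infty}\approx\lambda^{\frac54-(\sigma-\frac14)(1-\frac1{2\theta})}.
\]
The exponent is positive for $\theta<\theta(\sigma)$. This contradiction proves Theorem~\ref{t:global}(c).

\section{Asymptotic completeness}\label{s:final}

In this section the small parameters may also depend on $(\theta_0,\sigma_0)$. Note that $\delta$ in \eqref{limit} does not depend on $\nu$. We will repeatedly use the interpolation inequalities
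\begin{equation}\label{interp}
[w]_{\theta_0}\lesssim\|w\|_*^{1-\theta_0/\theta'}[w]_{\theta'}^{\theta_0/\theta'}\quad(\theta_0<\theta'\le1),\qquad
\|w\|_{E^{\sigma_0}}\lesssim\|w\|_*^c\|w\|_{E^\sigma}^{1-c}.
\end{equation}

\subsection{Regularity of the profile}
When $\|\W\|_{L^\infty}\ll1$, the conserved Hamiltonian $\mathcal E$ of \eqref{ww} is comparable to $\|W\|_{L^2}^2+\|Q\|_{\dot H^{1/2}}^2$, see \cite{HIT}. The difference $Q_\alpha-R=R\W$ is a product of holomorphic functions, so Cauchy-Schwarz on the Fourier side gives $\|R\W\|_{\dot H^{-1/2}}\lesssim\|R\|_{L^2}\|\W\|_{L^2}$. Thus
\begin{equation}\label{ham}
\mathcal E^{\frac12}+\|u\|_{E^1}^2\approx\|u\|_{L^2}+\|u\|_{E^1}^2.
\end{equation}
Under the hypothesis of Theorem~\ref{t:complete}(a) we therefore have $\mathcal E\lesssim\epsilon^2$, and
\[
\|\Psi_t\|_{L^2}\lesssim\|\tW\|_{L^2}+\|\tQ\|_{\dot H^{1/2}}\lesssim\mathcal E^{\frac12}+\|u\|_Z\|u\|_{E^\sigma}\lesssim\epsilon.
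\]
Hence $\|\Psi\|_{L^2}\lesssim\epsilon$. Interpolating between $L^2$ and $\dot H^1$ in \eqref{limit}, and using \eqref{compare}, we get
\begin{equation}\label{rate}
\|\check\Psi_t-\check\Psi\|_*+\|u(t)-e^{it\Lambda}\FF^{-1}\Phi_t\Psi\|_*\lesssim\epsilon t^{-\delta/4}.
\end{equation}
Next, $\widehat{\D_hf}(\xi)=e^{3h/4}\hat f(e^h\xi)$, so \eqref{Y-bound} and \eqref{Phi-lip} give
\[
\|(\D_h-1)\check\Psi_t\|_*\lesssim\ln(2t)\big(\|(\D_h-1)f\|_*+h\|f\|_*\big).
\]
By Proposition~\ref{p:profile}, $\|\check\Psi_t\|_{\WH^{\theta,\sigma}}\lesssim\epsilon t^{2\nu}$. By \eqref{interp} and \eqref{rate}, the dyadic increments of $\check\Psi_t$ are summable in $\WH^{\theta_0,\sigma_0}$, with sum $O(\epsilon)$. This proves the first claim in Theorem~\ref{t:complete}(a).

\subsection{Solving backward in time}
Let $\B_0$ be the closed ball of radius $\epsilon^{\frac12}$ in $\WH^{\theta_0,\sigma_0}$. Theorem~\ref{t:global} and Proposition~\ref{p:energy} apply to data in $\B_0$. From now on $\kappa$ denotes an exponent of size $O(\epsilon)$. The generator of scaling at time $T$ is
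\[
\S_TU=T\V(U)+2\alpha U_\alpha-2U.
\]

\begin{lemma}\label{l:back}
Let $y\to(T(y),U(y))$ be a $C^1$ curve in $[1,\infty)\times E^\infty$, with $\alpha U_\alpha$ locally bounded in $E^\infty$. Let $I(y)$ be the value at time $0$ of the solution which equals $U(y)$ at time $T(y)$. The set of $y$ for which $I(y)$ exists and lies in $\B_0$ is closed. Near each of its points, $I$ is defined, is continuous in $\WH^{\theta_0,\sigma_0}$, and satisfies
\[
\|I\|_{\dot H^\sigma}\lesssim T^\kappa\|U\|_{\dot H^\sigma},\qquad
\|I\|_*+[I]_1\lesssim T^\kappa\|\S_TU\|_*,\qquad
\|I_y\|_*\lesssim T^\kappa\|U_y-T_y\V(U)\|_*.
\]
\end{lemma}

\begin{proof}
If $I(y)\in\B_0$, then the corresponding solution $u$ has $t^{-\frac12}$ decay in $X$. By continuous dependence, so do the solutions for nearby $y$, up to time $T(y)$. Hence \eqref{two-way} applies to them.

The functions $\S_tu$ and $u_y$ are derivatives of smooth families of solutions, so they solve the linearized equation. At time $T$ they equal $\S_TU$ and $U_y-T_y\V(U)$. Also, $\|\S_0I\|_*\approx\|I\|_*+[I]_1$, because $\alpha\partial_\alpha+\frac14$ is skew-adjoint in $\dot H^{\frac14}$. This gives the three bounds, and continuity follows from \eqref{interp}.

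For closedness, let $y_n\to y$ with $I(y_n)\in\B_0$. The associated solutions exist globally, and on compact time intervals they are uniformly small in $X$ and bounded in every $\dot H^s$, $s\ge1$. By continuous dependence, the solution issued backward from $U(y)$ inherits these bounds, and so continues to time $0$. Then $I(y_n)\to I(y)$ in $\dot H^{\frac14}$, and $\B_0$ is closed under such limits.
\end{proof}

Consequently, to show that a curve $I$ which starts in $\B_0$ stays there, it suffices to prove $\|I\|_{\WH^{\theta_0,\sigma_0}}\lesssim\epsilon$ on every initial interval on which $I\in\B_0$.

\subsection{Existence}
Let $\Psi$ be as in Theorem~\ref{t:complete}(b). By Lemma~\ref{l:L1}, $\xi^2|\Psi|\lesssim\epsilon$. With $L=t^\beta$, we regularize the profile by setting
\[
\check\Psi^t=(P_{\le L^4}-P_{\le L^{-4}})M_L\check\Psi,\qquad\psi(t)=\Phi_t\Psi^t.
\]
Then $\psi(1)=0$, and both $\epsilon^{-1}\psi$ and $\epsilon^{-1}t\psi_t$ are tame. We use \eqref{ML} and \eqref{Phi-lip}, together with the $L^2\cap\dot H^\sigma$ bound for the frequency cutoffs. With $S=t\partial_t+2\alpha\partial_\alpha$, they give $\|\check\psi\|_{H^\sigma}\lesssim\epsilon$ and
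\begin{equation}\label{psi}
\psi_t=\frac{2i}t\xi^4|\psi|^2\psi+\hat{\mathfrak r},\qquad
\|\FF^{-1}(\psi-\Phi_t\Psi)\|_*+t\|\mathfrak r\|_*+L^{-1}\|S\check\psi\|_*\lesssim\epsilon L^{-\theta}\ln(2t).
\end{equation}

Our approximate solution is the classical third order Stokes wave with a slowly varying amplitude. Let $(W^0,R^0)$ correspond to $e^{it\Lambda}\check\psi$. Let $\zeta=-i\omega^2\cZ_t\psi$ and $P^t=P(1-P_{\le t^{-1/2}})$. We define $u^{app}$ by
\[
W=W^0+P^t\big[i\omega^{-2}(\zeta^2+\tfrac32\zeta^3)\big],\qquad
R=R^0+P^t\big[\omega^{-1}(\zeta^2+\tfrac32\zeta^3+\tfrac12|\zeta|^2\zeta)\big].
\]

\begin{lemma}\label{l:app}
We have $\|u^{app}-e^{it\Lambda}\check\psi\|_{H^\sigma}\lesssim\epsilon t^{-\frac18}$, and
\[
t\|u^{app}_t-\V(u^{app})\|_*+L^{-1}\|\S_tu^{app}\|_*\lesssim\epsilon L^{-\theta}\ln(2t).
\]
\end{lemma}

\begin{proof}
The two corrections are $O_2$. So are their images under $S$, since $S\phi=0$ and $S\omega=-\omega$. On the range of $P^t$ the operator $\Lambda^{-1}$ costs at most $t^{\frac14}$, which gives the first bound. Since $S$ commutes with $e^{it\Lambda}$, \eqref{psi} then yields $\|Su^{app}\|_*\lesssim\epsilon L^{1-\theta}\ln(2t)$. It remains to estimate $u_t^{app}-\V(u^{app})$.

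We set aside the term $e^{it\Lambda}\mathfrak r$, which is controlled by \eqref{psi}, and write $\simeq$ for equality modulo $O_4$. By Lemma~\ref{l:wkb}(a),
\[
W^0_t+R^0\simeq-\tfrac12\omega^{-1}|\zeta|^2\zeta,\qquad R^0_t-iW^0_\alpha\simeq\tfrac i2|\zeta|^2\zeta.
\]
We add the corrections, using Lemma~\ref{l:wkb}(b) and $\phi_t=\omega$, to get
\begin{equation}\label{lin-part}
W_t+R\simeq-\omega^{-1}(\zeta^2+3\zeta^3),\qquad R_t-i\W\simeq i|\zeta|^2\zeta.
\end{equation}
For the nonlinear terms, we have modulo $O_3$
\begin{gather*}
\W=\zeta+2\zeta^2,\qquad Y=\zeta+\zeta^2,\qquad R=\omega^{-1}(\zeta+\zeta^2),\\
R_\alpha=-i\omega(\zeta+2\zeta^2),\qquad b=\omega^{-1}\big(2\Re(\zeta+\zeta^2)-|\zeta|^2\big).
\end{gather*}
Here we used that $2\Re Ph=h$ for real $h$. It follows that $m\simeq0$ and $a\simeq|\zeta|^2(1+\zeta+\bar\zeta)$, and then
\begin{gather*}
g\simeq\omega^{-1}(\zeta^2+3\zeta^3),\qquad i\W Y\simeq i(\zeta^2+3\zeta^3),\qquad ia(1-Y)\simeq i|\zeta|^2(1+\bar\zeta),\\
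bR_\alpha\simeq-i\big(\zeta^2+3\zeta^3+|\zeta|^2(1+\zeta+\bar\zeta)\big).
\end{gather*}
Thus $k\simeq-i|\zeta|^2\zeta$. Comparing with \eqref{lin-part}, both $W_t+R+g$ and $R_t-i\W+k$ are $O_4$. We estimate the first in $H^1$ and the second in $L^{\frac43}\subset\dot H^{-\frac14}$. Their contribution to $\|u_t^{app}-\V(u^{app})\|_*$ is $O(\epsilon t^{-\frac54+C\beta})$, which suffices.
\end{proof}

We apply Lemma~\ref{l:back} with $y=T$ and $U=u^{app}(T)$, so that $I(1)=0$. As long as $I$ stays in $\B_0$, with $L=T^\beta$ we have
\[
\|I_T\|_*\lesssim\epsilon T^{-1+\nu}L^{-\theta},\qquad[I]_1\lesssim\epsilon T^\nu L^{1-\theta},\qquad\|I\|_{\dot H^\sigma}\lesssim\epsilon T^\nu.
\]
By \eqref{interp} with $\theta'=1$, for $T\le T'\le2T$ this gives
\begin{equation}\label{I-inc}
\|I(T')-I(T)\|_{\WH^{\theta_0,\sigma_0}}\lesssim\epsilon T^\nu(L^{\theta_0-\theta}+L^{-c})\lesssim\epsilon T^{-c\beta}.
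\end{equation}
Hence $I$ stays in $\B_0$ for all $T$, and converges to some $u_0$ with $\|u_0\|_{\WH^{\theta_0,\sigma_0}}\lesssim\epsilon$. Conservation of $\mathcal E$, together with \eqref{ham} at times $T$ and $0$, gives $\|I(T)\|_{L^2}\lesssim\epsilon$. Thus $\|u_0\|_{L^2}\lesssim\epsilon$.

By \eqref{lip}, the solution with data $u_0$ satisfies
\[
\|u(T)-u^{app}(T)\|_*\lesssim T^\kappa\|u_0-I(T)\|_*\lesssim\epsilon T^{-c\beta}.
\]
By Lemma~\ref{l:app} and \eqref{psi}, the same bound holds with $e^{iT\Lambda}\FF^{-1}\Phi_T\Psi$ in place of $u^{app}(T)$. We compare this with \eqref{asymptotics} on compact subsets of $\{\xi\ne0\}$ and use \eqref{Phi-lip}. It follows that the profile of $u$ is $\Psi$, which proves Theorem~\ref{t:complete}(b).

\subsection{Uniqueness}
Let $u^0,u^1$ be solutions as in Theorem~\ref{t:complete}(a), with the same profile. Fix a large $T$ and set $L=T^{\delta/4}$. For $j=0,1$, let $U^j$ be the value at time $T$ of the smooth solution with data $I^j=P_{\le L}M_Lu^j(0)$. These data have size $O(\epsilon)$ in $\WH^{\theta,\sigma}$, so the $U^j$ satisfy \eqref{size} at time $T$. By \eqref{ML}, Proposition~\ref{p:energy} and \eqref{rate},
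\begin{equation}\label{ends}
\|U^1-U^0\|_*+L^{-1}\|\S_TU^j\|_*\lesssim\epsilon T^\kappa L^{-\theta}.
\end{equation}

We join $U^0$ to $U^1$ by a path which is straight in the normal form variable. Let $n(U)=U+\Pi B(U,U)$, with $\Pi$ taken at time $T$, and let $n^y=(1-y)n(U^0)+yn(U^1)$ for $y\in[0,1]$. By \eqref{B-lip} and \eqref{B-small}, the map $U\to n^y-\Pi B(U,U)$ is a contraction in the norm $\|\cdot\|_*$ on the complete set
\[
\big\{U:\ \|U-n^y\|_{E^\sigma}+T^{\frac12}\|U-n^y\|_Z\le\epsilon\big\}.
\]
Its fixed point $U(y)$ solves $n(U)=n^y$, satisfies \eqref{size}, and equals $U^j$ at $y=j$.

The derivative $dn(U)=1+2\Pi B(U,\cdot)$ is uniformly invertible in $\dot H^{\frac14}$, and $U-n^y$ has bounded frequency support. The implicit function theorem, applied in $y$ and in the dilation parameter, therefore shows that $U(y)$ has the regularity required in Lemma~\ref{l:back}.

The identity \eqref{N} and the homogeneity of $B$ give
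\begin{align*}
dn(U)\V(U)&=i\Lambda n(U)+\Pi N(U)+(1-\Pi)\cQ(U),\\
dn(U)(\alpha U_\alpha)&=\alpha\partial_\alpha n(U)+\big(\Pi+[\Pi,\alpha\partial_\alpha]\big)B(U,U).
\end{align*}
The commutator is a bounded multiplier supported in $|\xi|\approx\Theta$. Hence, by Proposition~\ref{p:nf},
\[
dn(U)\S_TU=(iT\Lambda+2\alpha\partial_\alpha)n(U)+O_{\dot H^{1/4}}(\epsilon T^{2\nu}).
\]
Along our path the main term is affine in $y$. So \eqref{ends} extends to the whole path:
\[
\|U_y\|_*+L^{-1}\|\S_TU(y)\|_*\lesssim\epsilon T^{2\nu}L^{-\theta}.
\]

We now apply Lemma~\ref{l:back} with $T$ fixed. Arguing as in \eqref{I-inc}, as long as $I$ stays in $\B_0$ we have
\[
\|I(y)-I^0\|_{\WH^{\theta_0,\sigma_0}}\lesssim\epsilon T^{3\nu}(L^{\theta_0-\theta}+L^{-c})\lesssim\epsilon T^{-c\delta}.
\]
This bound therefore holds up to $y=1$, where $I(1)=I^1$. As $T\to\infty$ we have $I^j\to u^j(0)$ in $\dot H^{\frac14}$, so $u^0(0)=u^1(0)$. The proof of Theorem~\ref{t:complete} is complete.

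\begin{thebibliography}{99}

\bibitem{AIT1} A.~Ai, M.~Ifrim and D.~Tataru, \emph{Two dimensional gravity waves at low regularity I: Energy estimates}, arXiv:1910.05323.

\bibitem{AIT2} A.~Ai, M.~Ifrim and D.~Tataru, \emph{Two-dimensional gravity waves at low regularity II: Global solutions}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 39 (2022); arXiv:2009.11513.

\bibitem{AD} T.~Alazard and J.-M.~Delort, \emph{Global solutions and asymptotic behavior for two dimensional gravity water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{HN} N.~Hayashi and P.~I.~Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. 120 (1998).

\bibitem{HIT} J.~K.~Hunter, M.~Ifrim and D.~Tataru, \emph{Two dimensional water waves in holomorphic coordinates}, Comm. Math. Phys. 346 (2016).

\bibitem{IPT} M.~Ifrim, B.~Pineau and D.~Tataru, \emph{Rough global solutions for 3D gravity waves with nonlocalized data}, arXiv:2611.36584.

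\bibitem{IT-nls} M.~Ifrim and D.~Tataru, \emph{Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension}, Nonlinearity 28 (2015).

\bibitem{IT} M.~Ifrim and D.~Tataru, \emph{Two dimensional water waves in holomorphic coordinates II: global solutions}, Bull. Soc. Math. France 144 (2016).

\bibitem{IT-wp} M.~Ifrim and D.~Tataru, \emph{Testing by wave packets and modified scattering in nonlinear dispersive pde's}, arXiv:2204.13285.

\bibitem{IP} A.~D.~Ionescu and F.~Pusateri, \emph{Global solutions for the gravity water waves system in 2d}, Invent. Math. 199 (2015).

\bibitem{Ozawa} T.~Ozawa, \emph{Long range scattering for nonlinear Schr\"odinger equations in one space dimension}, Comm. Math. Phys. 139 (1991).

\bibitem{Tartar} L.~Tartar, \emph{Interpolation non lin\'eaire et r\'egularit\'e}, J. Funct. Anal. 9 (1972).

\bibitem{Wang} X.~Wang, \emph{Global infinite energy solutions for the 2D gravity water waves system}, Comm. Pure Appl. Math. 71 (2018).

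\bibitem{Wu} S.~Wu, \emph{Almost global wellposedness of the 2-D full water wave problem}, Invent. Math. 177 (2009).

\bibitem{Zheng} F.~Zheng, \emph{Long-term regularity of 3D gravity water waves}, Comm. Pure Appl. Math. 75 (2022).

\end{thebibliography}

\end{document}
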